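\documentclass[11pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lm}[thm]{LEMMA}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\W}{\mathcal W}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\B}{\mathcal B}
\newcommand{\PP}{\mathcal P_2}
\newcommand{\Q}{\mathsf Q}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lanbox}{\hfill$\blacksquare$\medskip}

\begin{document}

\title{{\bf A BRUNN-MINKOWSKI INEQUALITY FOR THE COULOMB ENERGY VIA HELE-SHAW FLOWS}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Any two probability measures on $\R^d$, $d\ge2$, have a coupling along which the Coulomb energy is convex. We prove this, in a sharp form, by expanding the energy along a Hele-Shaw flow, and we treat the Riesz kernels $|x|^{-\lambda}$, $d-1\le\lambda<d$, as well. It follows that the aggregation equation with Newtonian repulsion converges exponentially to equilibrium for every uniformly convex confinement, and for every power law attraction of exponent $q\ge2$.
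\end{abstract}

\noindent{\bf keywords:} Coulomb energy $|$ Hele-Shaw flow $|$ Brunn-Minkowski $|$ aggregation equation.

\section{Introduction}

In dimension two and higher, the Coulomb energy is not displacement convex. This has kept the usual transport methods away from problems in which charges repel one another and are held together by convex forces. We show that convexity is restored by a different choice of coupling. The proof rests on an identity that writes the energy as an integral of capacities along a Hele-Shaw flow. It reduces the problem to a sharp inequality for harmonic functions, which we obtain from a minimum principle.

Throughout, $d\ge2$ and
\begin{equation}\label{range}
\lambda=d-2\quad\text{(the Coulomb case)}\qquad\text{or}\qquad d-1\le\lambda<d\ .
\end{equation}
We put $g(r)=r^{-\lambda}$ if $\lambda>0$, and $g(r)=-\log r$ if $\lambda=0$. The potential and the energy of a measure $\mu$ are
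$$
U_\mu(x)=\int g(|x-y|)\dd\mu(y)\ ,\qquad \W[\mu]=\frac12\int U_\mu\dd\mu\ .
$$
We write $\PP$ for the probability measures on $\R^d$ with finite second moment, and $d_2$ for the $2$-Wasserstein distance.

\subsection{Convexity of the energy}

For $\mu\in\PP$ of finite energy, define a length $R(\mu)$ by
$$
g(R(\mu))=2\W[\mu]\ .
$$
If $\pi$ is a coupling of $\mu_0$ and $\mu_1$, let $\mu_t$ be the image of $\pi$ under
$$
(x_0,x_1)\mapsto x_t:=(1-t)x_0+tx_1\ .
$$
When $\pi$ is the optimal coupling, this is McCann's displacement interpolation \cite{Mc}. Along it, $\W$ is convex in one dimension \cite{CHSV}. For $d\ge2$ it is not, as one sees by sliding two small distant balls of charge slightly past each other. Our main result is the following.

\begin{thm}\label{main}
Assume (\ref{range}), and let $\mu_0,\mu_1\in\PP$ have finite energy. There is a coupling $\pi$ of $\mu_0$ and $\mu_1$ such that, for all $0\le t\le1$,
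\begin{equation}\label{bm}
R(\mu_t)\ge(1-t)R(\mu_0)+tR(\mu_1)\ .
\end{equation}
In particular, since $g$ is convex and decreasing,
\begin{equation}\label{conv}
\W[\mu_t]\le(1-t)\W[\mu_0]+t\W[\mu_1]\ .
\end{equation}
\end{thm}

A compact set $K$ is {\em non-polar} if it carries a probability measure of finite energy. Its equilibrium measure $\omega_K$ is then the one of least energy, and $r(K):=R(\omega_K)$ is its capacity, normalized to scale as a length. Taking $\mu_i=\omega_{K_i}$ in (\ref{bm}) gives
\begin{equation}\label{cap}
r\big((1-t)K_0+tK_1\big)\ge(1-t)r(K_0)+t\,r(K_1)\ .
\end{equation}
This is an equality for balls, so (\ref{bm}) is sharp. Inequality (\ref{cap}) was proved by Pommerenke \cite{Po} for the logarithmic capacity of planar continua. For convex bodies it was proved by Borell \cite{Bo} for the Newtonian capacity, and by Novaga and Ruffini \cite{NR} for $\lambda=d-1$. On the line, the functional form of (\ref{conv}) for the logarithmic kernel is Ledoux's free Brunn-Minkowski inequality \cite{Le}. We know of no earlier inequality of this kind for general measures in $d\ge2$.

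\subsection{The aggregation equation}

Let $V$ and $A$ be convex $C^1$ functions on $\R^d$ that are bounded below, with $A$ even. The functional
\begin{equation}\label{E}
\E[\mu]=\W[\mu]+\int V\dd\mu+\frac12\iint A(x-y)\dd\mu(x)\dd\mu(y)
\end{equation}
has as its Wasserstein gradient flow the equation
\begin{equation}\label{agg}
\frac{\partial\rho}{\partial\tau}=\nabla\cdot(\rho\,\xi_\rho)\ ,\qquad \xi_\rho=\nabla(U_\rho+V+A*\rho)\ .
\end{equation}
The last two terms in (\ref{E}) are convex along {\em every} coupling. Thus it does not matter that the coupling in Theorem~\ref{main} is not the optimal one. This lets us address two problems about (\ref{agg}).

The first concerns a general confinement, with $A=0$. Carrillo, Huang, Santos and V\'azquez \cite{CHSV} proved exponential convergence for $d=1$, and asked what happens for a general drift $\nabla V$. The results we know in higher dimensions use the symmetry or the explicit form of $V$. Shu and Tadmor \cite{ST} obtain algebraic rates in the Coulomb case for radial $V$. For quadratic $V$, convergence and a Talagrand-type inequality are proved in \cite{CGPS} for a class of anisotropic Riesz kernels. For general $V$ there are transport inequalities in the $1$-Wasserstein distance \cite{CHM}. We show that $D^2V\ge\kappa>0$ alone implies the entropy-dissipation inequality and the quadratic transport inequality, with the constants of the Bakry-Emery theory. The energy then decays at the sharp rate $e^{-2\kappa\tau}$.

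The second concerns Newtonian repulsion with $V=0$ and $A(x)=|x|^q/q$. Fetecau, Huang and Kolokolnikov \cite{FHK} constructed a radial steady state for $q\ge2$, and found numerically that it attracts all solutions. This is known for $q=2$ \cite{FHK,BLL}. Uniqueness of steady states is known for attractions close to the quadratic one \cite{ST}. Uniqueness and symmetry of minimizers are known for $2\le q\le4$, where $\E$ is convex in the linear sense \cite{Lo,CS}. We prove that for every $q>1$ the minimizer is unique up to translation and radial, and that there is no other bounded steady state of compact support. For every $q\ge2$ we prove that it attracts all bounded solutions exponentially fast.

\subsection{The Hele-Shaw flow}

The plan of the proof resembles that of Carlen, Carrillo and Loss \cite{CCL}. Along any evolution of the form $\partial\mu=\Delta P$, the Coulomb potential changes by a multiple of $P$, so the derivative of the nonlocal energy is a local quantity. Using the fast diffusion equation, they write the deficit in the Hardy-Littlewood-Sobolev inequality as a time integral of the deficit in a sharp local inequality.

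We use instead the Hele-Shaw flow, in which $P$ is the capacitary potential of the current support. It builds a given measure $\mu$ out of nothing, through measures $\mu^m$ of mass $m$ and support $S_m$. Formally, $\partial_m\mu^m=\omega_{S_m}$. This description of weighted equilibrium measures is due to Buyarov and Rakhmanov \cite{BR} on the line; see \cite{HM} for the plane. What we need of it is proved in Section 2.

We use the following facts from potential theory, all of which are in \cite{La}.

\begin{itemize}
\item[(P1)] If $\nu\ne0$ is a difference of two finite measures of finite energy, then $\W[\nu]>0$. For $\lambda=0$ one must also assume that $\nu$ is supported in a ball of diameter $1$, or that it is a difference of two elements of $\PP$.
\item[(P2)] $U_{\omega_K}\le g(r(K))$ on $\R^d$. Equality holds on $K$ outside a set that is null for every measure of finite energy. If $K$ is a finite union of closed cubes, then $U_{\omega_K}$ is continuous and equality holds on all of $K$.
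\item[(P3)] If compact sets $K_n$ decrease to a non-polar set $K$, then $r(K_n)\to r(K)$, and $\omega_{K_n}\to\omega_K$ weakly.
\end{itemize}
We also use that $\W$ is lower semicontinuous along weakly convergent sequences with bounded second moments.

\section{The energy along the Hele-Shaw flow}

Let $\mu$ be a probability measure with bounded density, supported in a closed ball $B$. If $\lambda=0$, assume that $B$ has diameter $1$, so that the kernel is non-negative on $B\times B$. The function $\phi:=-U_\mu$ is continuous. For $m>0$ let
\begin{equation}\label{F}
F(m)=\min\Big\{\W[\nu]+\int\phi\dd\nu\ :\ \nu\ge0\text{ is a measure on $B$ of mass }m\Big\}\ .
\end{equation}
The functional being minimized equals $\W[\nu-\mu]-\W[\mu]$. By compactness and (P1) there is a unique minimizer $\mu^m$. Moreover $\mu^1=\mu$ and $F(1)=-\W[\mu]$. Let $S_m$ be the support of $\mu^m$, and put $\omega_m=\omega_{S_m}$ and $r_m=r(S_m)$.

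\begin{thm}\label{flow}
The function $m\mapsto r_m$ is non-decreasing, and
\begin{equation}\label{identity}
\W[\mu]=\int_0^1m\,g(r_m)\dd m\ .
\end{equation}
Moreover, let $m_j=(j-\frac12)/N$ for $1\le j\le N$. Then, as $N\to\infty$,
\begin{equation}\label{riemann}
\frac1N\sum_{j=1}^Nm_j\,g(r_{m_j})\to\W[\mu]\qquad\text{and}\qquad\frac1N\sum_{j=1}^N\omega_{m_j}\to\mu\quad\text{weakly}.
\end{equation}
\end{thm}

\noindent{\bf Proof:} Let $c(m)=m^{-1}\int(U_{\mu^m}+\phi)\dd\mu^m$, and note that $c(1)=0$. The first variation in (\ref{F}) gives $\int(U_{\mu^m}+\phi)\dd\nu\ge c(m)$ for every probability measure $\nu$ on $B$ of finite energy. Applying this to normalized restrictions of $\nu$, we find
\begin{equation}\label{EL}
U_{\mu^m}+\phi\ge c(m)\quad\nu\text{-a.e.},\qquad U_{\mu^m}+\phi\le c(m)\quad\text{on }S_m\ .
\end{equation}
The second statement holds because the first is an equality $\mu^m$-a.e., and $U_{\mu^m}$ is lower semicontinuous.

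Expanding the quadratic functional about $\mu^m$, and using (P1) and (\ref{EL}), we get $F(m')\ge F(m)+c(m)(m'-m)$. Thus $F$ is convex, $c$ is non-decreasing, and $F'=c$ a.e. Since $F(0+)=0$ and $c\ge\min_B\phi$,
\begin{equation}\label{intc}
\int_0^1c(m)\dd m=F(1)=-\W[\mu]\ .
\end{equation}

Next, integrate (\ref{EL}) against $\omega_K$, where $K\subset B$ is compact and non-polar, and use (P2). The result is
\begin{equation}\label{MS}
c(m)\le m\,g(r(K))+\int\phi\dd\omega_K\ ,\qquad\text{with equality for }K=S_m\ .
\end{equation}
(The right side is the functional of Mhaskar and Saff \cite{MS}.) So $c$ is a minimum of affine functions of $m$. It is therefore concave, with supergradient $g(r_m)$ at $m$. Hence $g(r_m)$ is non-increasing and equals $c'(m)$ a.e. Integration by parts in (\ref{intc}) now gives (\ref{identity}).

The function $m\,g(r_m)=c(m)-\int\phi\dd\omega_m$ is bounded on $(0,1]$ and has at most countably many discontinuities. Its Riemann sums converge, which is the first half of (\ref{riemann}).

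For the second half, we observe that for any compactly supported probability measures $\nu_1,\dots,\nu_N$,
\begin{equation}\label{layers}
U_{\nu_j}\le b_j\ \text{ on $\R^d$ for all }j\qquad\Longrightarrow\qquad\W\Big[\frac1N\sum_j\nu_j\Big]\le\frac1N\sum_jm_jb_j\ .
\end{equation}
Indeed, $\int U_{\nu_i}\dd\nu_k\le b_{\max\{i,k\}}$, and there are $2j-1$ ordered pairs with maximum $j$. Let $\nu^N=N^{-1}\sum_j\omega_{m_j}$. By (\ref{layers}), (P2) and (\ref{MS}),
$$
\W[\nu^N]+\int\phi\dd\nu^N\le\frac1N\sum_jc(m_j)\longrightarrow F(1)\ .
$$
Every weak limit of $\nu^N$ is thus a minimizer of mass one, and so equals $\mu$. \lanbox

The content of (\ref{identity}) is that the crude bound (\ref{layers}) loses nothing along the Hele-Shaw flow. It therefore suffices to interpolate between the layers of two such flows, keeping control of the maximum of the potential. The next theorem, proved in Sections 3 and 4, does this.

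\begin{thm}\label{layer}
Let $K_0$ and $K_1$ be non-polar compact sets. There is a coupling of $\omega_{K_0}$ and $\omega_{K_1}$ whose interpolants $\nu_t$ satisfy
\begin{equation}\label{sup}
U_{\nu_t}(z)\le g\big((1-t)r(K_0)+t\,r(K_1)\big)\qquad\text{for all }z\in\R^d,\ 0\le t\le1\ .
\end{equation}
\end{thm}

\noindent{\bf Proof of Theorem~\ref{main}:} Suppose first that $\mu_0$ and $\mu_1$ have bounded densities and compact supports. Since $R$ scales as a length, we may assume that both lie in a ball of diameter $1$. Run the flow for each of them, obtaining sets $S^i_m$ of capacity $r^i_m$, $i=0,1$. Let $\pi_j$ be the coupling given by Theorem~\ref{layer} for $S^0_{m_j}$ and $S^1_{m_j}$. Let $\pi^N=N^{-1}\sum_j\pi_j$, with interpolants $\mu^N_t$.

The weights $2m_j/N$ sum to one. For a positive sequence $(a_j)$, the quantity
$$
\langle a\rangle:=g^{-1}\Big(\sum_j\frac{2m_j}N\,g(a_j)\Big)
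$$
is its power mean of exponent $-\lambda\le0$, and so is a concave function of the sequence. Let $r^i$ denote the sequence $(r^i_{m_j})$. By (\ref{sup}) and (\ref{layers}),
$$
R(\mu^N_t)\ge\big\langle(1-t)r^0+tr^1\big\rangle\ge(1-t)\langle r^0\rangle+t\langle r^1\rangle\ .
$$
By (\ref{riemann}), $\langle r^i\rangle\to R(\mu_i)$, and a subsequence of $\pi^N$ converges weakly to a coupling $\pi$ of $\mu_0$ and $\mu_1$. Lower semicontinuity of $\W$ gives (\ref{bm}) for every $t$.

In general, restrict $\mu_i$ to a large ball, normalize, and mollify. The energy of the normalized restriction converges by dominated convergence. Mollifying does not increase it, since $\W$ is translation invariant and, by (P1), convex in the linear sense. We obtain measures $\mu_{i,n}$ of the previous kind, with bounded second moments, such that $\mu_{i,n}\to\mu_i$ weakly and $\liminf R(\mu_{i,n})\ge R(\mu_i)$. Their couplings are tight, and any weak limit satisfies (\ref{bm}). \lanbox

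\section{The capacitary inequality and a minimum principle}

We prove Theorem~\ref{layer} in its dual form. For $\delta>0$, let $g_\delta(x)=g\big(\sqrt{|x|^2+\delta^2}\big)$.

\begin{lm}\label{dual}
Let $K_0$ and $K_1$ be finite unions of closed cubes. Put $\omega_i=\omega_{K_i}$, $r_i=r(K_i)$ and $r_t=(1-t)r_0+tr_1$. Consider a finite sum
$$
\Gamma(x_0,x_1)=\sum_j\alpha_j\,g_{\delta_j}(x_{t_j}-z_j)\ ,\qquad\alpha_j,\delta_j>0\ ,\quad0<t_j<1\ ,\quad z_j\in\R^d\ .
$$
If $f_0,f_1\in C_c^\infty(\R^d)$ satisfy $\int f_i\dd\omega_i=0$, then
\begin{equation}\label{dualineq}
\min_{K_0\times K_1}\big[\Gamma(x_0,x_1)-f_0(x_0)-f_1(x_1)\big]\le\sum_j\alpha_j\,g(r_{t_j})\ .
\end{equation}
\end{lm}

\noindent{\bf Proof of Theorem~\ref{layer}:} The cases $t=0,1$ are (P2). For $0<t<1$, by monotone convergence, it suffices to find a coupling $\pi$ with
\begin{equation}\label{constraints}
\int g_\delta(x_t-z)\dd\pi\le g(r_t)\qquad\text{for all }\delta>0,\ z\in\R^d,\ 0<t<1\ .
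\end{equation}
These conditions pass to weak limits. By (P3), we may therefore assume that the $K_i$ are finite unions of cubes.

The set of couplings is convex and weakly compact. If (\ref{constraints}) had no solution, then some finite subfamily of these conditions would have none. Separating a compact convex set from an orthant in finite dimensions, we would find a function $\Gamma$ as in the lemma with
$$
\min_\pi\int\Gamma\dd\pi>\sum_j\alpha_j\,g(r_{t_j})\ .
$$
By Kantorovich duality, the left side is the supremum over $f_0,f_1$ of the left side of (\ref{dualineq}). This is a contradiction. \lanbox

To prove Lemma~\ref{dual}, we compare pairs of points at which the two capacitary potentials take the same value. This device, together with a rotation that matches the two gradients, was used by Rosay and Rudin \cite{RR} and by Weinkove \cite{We} to study convexity of level sets. The next lemma is the form of the rotation that we need.

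\begin{lm}\label{matrix}
For $p_0,p_1\in\R^n$, let
$$
C=(p_0\cdot p_1)I+p_0p_1^T-p_1p_0^T\ ,\qquad\Q=\begin{pmatrix}|p_1|^2I&C\\C^T&|p_0|^2I\end{pmatrix}.
$$
Then $\Q$ is positive semidefinite and annihilates the vector $(p_0,-p_1)$. For every $C^2$ function $\varphi$ on $\R^n$,
\begin{equation}\label{iso}
\tr\big(\Q\,D^2_{(x_0,x_1)}[\varphi(x_t)]\big)=|(1-t)p_1+tp_0|^2\,\Delta\varphi(x_t)\ .
\end{equation}
\end{lm}

\noindent{\bf Proof:} The antisymmetric part of $C$ has operator norm $(|p_0|^2|p_1|^2-(p_0\cdot p_1)^2)^{1/2}$. Hence $|Cv|\le|p_0||p_1||v|$, and this gives $\Q\ge0$. Direct computation shows that $Cp_1=|p_1|^2p_0$ and $C^Tp_0=|p_0|^2p_1$, which is the second claim. Finally, (\ref{iso}) follows from $C+C^T=2(p_0\cdot p_1)I$. \lanbox

\noindent{\bf Proof of Lemma~\ref{dual} for $\lambda=d-2$:} Let $D_i$ be the unbounded component of $\R^d\setminus K_i$. Put
$$
w_i=r_i^\lambda\,U_{\omega_i}\quad(\lambda>0)\ ,\qquad w_i=U_{\omega_i}+\log r_i\quad(\lambda=0)\ .
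$$
Then $w_i$ is continuous, equals $g(1)$ on $\partial D_i$, and is harmonic and less than $g(1)$ in $D_i$.

Let $h_i$ solve the Dirichlet problem in $D_i$ with boundary values $f_i$. We take the solution that vanishes at infinity if $d\ge3$, and the bounded one if $d=2$. It is continuous on $\overline{D_i}$ by the exterior cone condition. Since $\omega_i$ is harmonic measure seen from infinity, and $\int f_i\dd\omega_i=0$, the leading term of $h_i$ at infinity vanishes. Thus
\begin{equation}\label{asym}
w_i(x)=g(|x|/r_i)+O(|x|^{-\lambda-1})\ ,\qquad h_i(x)=O(|x|^{-\lambda-1})\ .
\end{equation}
On $\overline{D_0}\times\overline{D_1}$ define $\Psi=\Gamma(x_0,x_1)-h_0(x_0)-h_1(x_1)$. For $g(\infty)<\ell\le g(1)$, let
$$
M(\ell)=\min\big\{\Psi(x_0,x_1)\ :\ w_0(x_0)=w_1(x_1)=\ell\big\}\ .
$$
Since $\partial D_i\subset K_i$, the left side of (\ref{dualineq}) is at most $M(g(1))$.

We claim that {\em $M$ is concave}. Fix $\ell'<\ell<\ell''$ and $\beta\in\R$. On the compact set where $\ell'\le w_0,w_1\le\ell''$, minimize
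\begin{equation}\label{pen}
\Psi_\eps=\Psi-\beta w_0+\eps^{-1}(w_0-w_1)^2-\eps\big(|x_0|^2+|x_1|^2\big)\ ,
\end{equation}
where $w_i$ stands for $w_i(x_i)$. Suppose that at a minimum point both $w_0$ and $w_1$ lie strictly between $\ell'$ and $\ell''$. Then $D^2\Psi_\eps\ge0$ there.

Form $\Q$ from $p_i=\nabla w_i(x_i)$. If both gradients vanish, form it from $p_0=p_1=e$ instead, with $e$ a unit vector. In either case $\Q$ annihilates the gradient of $w_0-w_1$. Since $w_i$ and $h_i$ are harmonic, the operator $\tr(\Q D^2)$ gives zero on $h_0$, $h_1$, $w_0$ and $(w_0-w_1)^2$. Since $\Delta g_\delta\le0$, (\ref{iso}) shows that $\tr(\Q D^2\Gamma)\le0$. Therefore
\begin{equation}\label{contra}
0\le\tr(\Q D^2\Psi_\eps)\le-2d\eps\big(|p_0|^2+|p_1|^2\big)<0\ ,
\end{equation}
which is absurd.

So at a minimum point one of $w_0,w_1$ equals $\ell'$ or $\ell''$. The minimum value is at most $M(\ell)-\beta\ell$, and this forces $w_0-w_1\to0$ at these points as $\eps\to0$. Passing to a cluster point, we obtain
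$$
\min\big\{M(\ell')-\beta\ell',\ M(\ell'')-\beta\ell''\big\}\le M(\ell)-\beta\ell\ .
$$
Choosing $\beta$ so that the two numbers on the left agree proves the claim.

It remains to evaluate $M$ far away. Let $\ell=g(\varrho)$ with $\varrho\to\infty$. By (\ref{asym}) there are points $x_i=r_i\varrho(1+o(1))e$, on a common ray, with $w_i(x_i)=\ell$. Using them as competitors,
\begin{equation}\label{far}
M(\ell)\le\sum_j\alpha_j\,g(r_{t_j}\varrho)+o(\varrho^{-\lambda})\ .
\end{equation}

If $\lambda>0$, then $\Gamma\ge0$ and $h_i\to0$ at infinity, so $M(0+)\ge0$. By concavity, $M(1)\le M(\ell)/\ell$ for $0<\ell\le1$. Letting $\ell=\varrho^{-\lambda}\to0$ in (\ref{far}) gives (\ref{dualineq}).

If $\lambda=0$, put $\alpha=\sum_j\alpha_j$. On the level $\ell=-\log\varrho$, both $|x_0|$ and $|x_1|$ are $O(\varrho)$. Hence the concave function $M(\ell)-\alpha\ell$ is bounded below on $(-\infty,0]$, and so is non-increasing. Thus $M(0)\le M(\ell)-\alpha\ell$, and again (\ref{far}) gives (\ref{dualineq}). \lanbox

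\section{Proof for the Riesz kernels}

Let now $d-1\le\lambda<d$. Write $\lambda=d-2s$, and put $a=1-2s\in[0,1)$. Only Lemma~\ref{dual} remains to be proved. We make the problem local by the extension of Caffarelli and Silvestre \cite{CaSi}.

For a signed measure $\nu$ on a compact set $K$, and $X=(x,y)\in\R^d\times[0,\infty)$, let
$$
\widetilde U_\nu(X)=\int\big(|x-z|^2+y^2\big)^{-\lambda/2}\dd\nu(z)\ .
$$
Away from $K\times\{0\}$ this function is smooth up to $y=0$, where $\partial_y\widetilde U_\nu=0$. For $y>0$ it is annihilated by
$$
L=\Delta_X+\frac ay\,\partial_y\ .
$$
If $\nu\ge0$ and $U_\nu$ is continuous, then $\widetilde U_\nu$ is continuous on the closed half-space, by Dini's theorem.

\medskip
\noindent{\bf Proof of Lemma~\ref{dual} for $d-1\le\lambda<d$:} Put $w_i=r_i^\lambda\widetilde U_{\omega_i}$. This function is continuous and equals $1$ on $K_i\times\{0\}$. It is less than $1$ elsewhere. For $y>0$ this is clear from (P2). For $y=0$, note that $(-\Delta)^sU_{\omega_i}$ vanishes off $K_i$, while it would be positive at a global maximum.

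Write $f_i=U_{k_i}$, where $k_i$, a multiple of $(-\Delta)^sf_i$, is bounded and integrable. Sweep the positive and negative parts of $k_i$ onto $K_i$ \cite[Chapters IV and V]{La}. Every point of $K_i$ is regular, so the swept measures have continuous potentials, and their difference $\nu_i$ satisfies $U_{\nu_i}=f_i$ on $K_i$. Its total mass vanishes, because
$$
g(r_i)\,\nu_i(K_i)=\int U_{\omega_i}\dd\nu_i=\int f_i\dd\omega_i=0\ .
$$
Thus $h_i:=\widetilde U_{\nu_i}$ is continuous, and (\ref{asym}) holds with $X$ in place of $x$.

Extend $\Gamma$ to pairs of points of the half-space by replacing each term $g_\delta(x_t-z)$ with $\varphi(X_t)$, where $X_t=(1-t)X_0+tX_1$ and
$$
\varphi(x,y)=\big(|x-z|^2+(y+\delta)^2\big)^{-\lambda/2}\ .
$$
This function satisfies $\partial_y\varphi<0$ and $\Delta\varphi=-a(y+\delta)^{-1}\partial_y\varphi$. Define $\Psi$, $M$ and $\Psi_\eps$ as before, now for pairs $(X_0,X_1)$ in the closed half-space. The last term of (\ref{pen}) still involves only $x_0$ and $x_1$.

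We must again exclude a minimum of $\Psi_\eps$ at which both $w_i$ lie strictly between $\ell'$ and $\ell''$. At such a point $X_i\notin K_i\times\{0\}$. If $y_i=0$, then $\partial_{y_i}\Psi_\eps=\partial_{y_i}\Gamma<0$, which is impossible at a minimum. So $y_0,y_1>0$, and there $\nabla\Psi_\eps=0$ and $D^2\Psi_\eps\ge0$.

Choose $p_0,p_1\in\R^{d+1}$ and $\Q$ as before, and consider the operator
$$
\mathcal A=\tr(\Q D^2)+a\Big(\frac{|p_1|^2}{y_0}\,\partial_{y_0}+\frac{|p_0|^2}{y_1}\,\partial_{y_1}\Big)\ .
$$
It acts as $|p_1|^2L$ on functions of $X_0$, and as $|p_0|^2L$ on functions of $X_1$. It therefore gives zero on $h_0$, $h_1$, $w_0$ and $(w_0-w_1)^2$. By (\ref{iso}),
\begin{equation}\label{sign}
\mathcal A[\varphi(X_t)]=a\,\partial_y\varphi(X_t)\left[(1-t)\frac{|p_1|^2}{y_0}+t\frac{|p_0|^2}{y_1}-\frac{|(1-t)p_1+tp_0|^2}{y_t+\delta}\right].
\end{equation}
The bracket is non-negative, because $|p|^2/y$ is jointly convex in $(p,y)$. Since $a\ge0$, we get $\mathcal A\Gamma\le0$. Hence (\ref{contra}) holds with $\mathcal A$ in place of $\tr(\Q D^2)$. So $M$ is concave, and the argument given in Section 3 for $\lambda>0$ completes the proof. \lanbox

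\section{Consequences of the convexity}

A first consequence is an inequality of Pr\'ekopa-Leindler type. For a Borel function $G:\R^d\to[0,\infty]$, let $\mathcal F(G)$ be the infimum of $\W[\mu]+\int G\dd\mu$ over $\PP$. Suppose that $\mathcal F(G_0)$ and $\mathcal F(G_1)$ are finite, and that $G(x_t)\le(1-t)G_0(x_0)+tG_1(x_1)$ for a fixed $t\in(0,1)$ and all $x_0,x_1$. Then (\ref{conv}) gives at once
$$
\mathcal F(G)\le(1-t)\mathcal F(G_0)+t\mathcal F(G_1)\ .
$$

We now turn to the functional $\E$ of (\ref{E}), defined on $\PP$. From here on we follow the arguments that are standard for displacement convex functionals \cite{Mc,Co,CMV}, with Theorem~\ref{main} in place of displacement convexity.

Call $\mu$ {\em regular} if it has compact support and $U_\mu\in C^1(\R^d)$. Every compactly supported bounded density is regular in the Coulomb case. In the Riesz case, so is every compactly supported density that is H\"older continuous with exponent greater than $a$. For regular $\mu$, put
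$$
\I[\mu]=\int|\xi_\mu|^2\dd\mu\ ,
$$
and call $\mu$ a {\em steady state} if $\I[\mu]=0$. Finally, let
$$
B_V(x,x')=V(x')-V(x)-\nabla V(x)\cdot(x'-x)\ge0\ ,
$$
and define $B_A$ in the same way.

\begin{lm}\label{tangent}
Let $\E[\mu_0]$ and $\E[\mu_1]$ be finite, and let $\pi$ be as in Theorem~\ref{main}. Put $v=x_1-x_0$ and
$$
\B=\int B_V(x_0,x_1)\dd\pi+\frac12\iint B_A(x_0-x_0',\,x_1-x_1')\dd\pi\dd\pi'\ ,
$$
where $\pi'$ is a copy of $\pi$ in the primed variables. Then
\begin{equation}\label{upper}
\limsup_{t\downarrow0}\frac{\E[\mu_t]-\E[\mu_0]}t\le\E[\mu_1]-\E[\mu_0]-\B\ .
\end{equation}
If $\mu_0$ is regular, then
\begin{equation}\label{tan}
\int\xi_{\mu_0}(x_0)\cdot v\dd\pi+\B\le\E[\mu_1]-\E[\mu_0]\ .
\end{equation}
\end{lm}

\noindent{\bf Proof:} As $t\downarrow0$, the non-negative quantity $t^{-1}[(1-t)V(x_0)+tV(x_1)-V(x_t)]$ increases to $B_V(x_0,x_1)$. The same holds for $A$. So (\ref{upper}) follows from (\ref{conv}) and monotone convergence.

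By (P1),
$$
\W[\mu_t]-\W[\mu_0]\ge\int\big[U_{\mu_0}(x_t)-U_{\mu_0}(x_0)\big]\dd\pi\ .
$$
If $\mu_0$ is regular, then $\nabla U_{\mu_0}$ is bounded and continuous, so we may divide by $t$ and pass to the limit. Since $V$ and $A$ lie above their tangent planes, and $\nabla A$ is odd, the left side of (\ref{upper}) is at least $\int\xi_{\mu_0}(x_0)\cdot v\dd\pi$. \lanbox

The lemma shows that the landscape of $\E$ is as simple as it could be.

\begin{thm}\label{landscape}
Every steady state of $\E$, and every $d_2$-local minimizer at which $\E$ is finite, is a global minimizer. If $V$ is strictly convex, there is at most one minimizer. If $V=0$ and $A$ is strictly convex, there is at most one up to translation. If in addition $A$ is radial, the minimizer is radial about its center of mass. In particular, this applies to $A(x)=|x|^q/q$ for all $q>1$.
\end{thm}

\noindent{\bf Proof:} Let $\mu_0$ be a steady state or a local minimizer. By (\ref{tan}) or (\ref{upper}) respectively, for every $\mu_1$ with $\E[\mu_1]<\infty$,
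\begin{equation}\label{gap}
\B\le\E[\mu_1]-\E[\mu_0]\ .
\end{equation}
So $\mu_0$ is a minimizer. If $\mu_1$ is another one, then $\B=0$. Strict convexity of $V$ then forces $v=0$ $\pi$-a.e., and strict convexity of $A$ forces $v$ to be constant $\pi$-a.e. For the symmetry, compare the minimizer with its rotations about its center of mass. \lanbox

\begin{thm}\label{lsi}
Suppose that $V-\frac\kappa2|x|^2$ is convex, with $\kappa>0$. Then $\E$ has a unique minimizer $\mu_*$, and
\begin{equation}\label{LSI}
\frac\kappa2\,d_2(\mu,\mu_*)^2\le\E[\mu]-\E[\mu_*]\le\frac1{2\kappa}\,\I[\mu]\ .
\end{equation}
The first inequality holds for all $\mu\in\PP$, and the second for all regular $\mu$.
\end{thm}

\noindent{\bf Proof:} Sublevel sets of $\E$ have bounded second moments, so a minimizer exists. We have
\begin{equation}\label{coerc}
\B\ge\frac\kappa2\int|v|^2\dd\pi\ .
\end{equation}
The first inequality is then (\ref{gap}) with $\mu_0=\mu_*$. The second is (\ref{tan}) with $\mu_0=\mu$ and $\mu_1=\mu_*$, since $\xi\cdot v+\frac\kappa2|v|^2\ge-|\xi|^2/(2\kappa)$. \lanbox

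Neither constant can be improved. For $V=\frac\kappa2|x|^2$ and $A=0$, translates of $\mu_*$ give equality in both.

We come now to the evolution. By a {\em bounded solution} of (\ref{agg}) we mean a weakly continuous curve of probability densities $\rho(\tau)$, $\tau\ge0$, that solves (\ref{agg}) in the sense of distributions. On each bounded time interval, the densities are required to be uniformly bounded and supported in a fixed ball. In the Coulomb case, this is the kind of solution produced by the method of characteristics \cite{FHK,BLL}.

\begin{thm}\label{dyn}
Let $\lambda=d-2$, and let $\rho$ be a bounded solution of (\ref{agg}).
\begin{itemize}
\item[(a)] $\E[\rho(\tau)]$ decreases to $\inf\E$ as $\tau\to\infty$.
\item[(b)] If $V-\frac\kappa2|x|^2$ is convex, with $\kappa>0$, then
\begin{equation}\label{rate}
\frac\kappa2\,d_2(\rho(\tau),\mu_*)^2\le\E[\rho(\tau)]-\E[\mu_*]\le e^{-2\kappa\tau}\big(\E[\rho(0)]-\E[\mu_*]\big)\ .
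\end{equation}
\item[(c)] If $V=0$ and $A(x)=|x|^q/q$, with $q\ge2$, then (\ref{rate}) holds with some $\kappa>0$ depending only on $d$, $q$ and $\E[\rho(0)]$. Here $\mu_*$ is the minimizer with the same center of mass as $\rho(0)$.
\end{itemize}
\end{thm}

\noindent{\bf Proof:} If $g$ is replaced by $g_\delta$ in $\E$, the resulting functional can be differentiated along $\rho$ by means of the weak formulation. Since $\nabla g_\delta$ converges in $L^1_{\rm loc}$ and $\rho$ is bounded, we may let $\delta\to0$. This gives
\begin{equation}\label{diss}
\frac{{\rm d}}{{\rm d}\tau}\E[\rho(\tau)]=-\I[\rho(\tau)]\ .
\end{equation}
Part (b) follows from (\ref{diss}) and (\ref{LSI}).

For (a), suppose that $\E[\rho(\tau)]\ge\E[\nu]+\eta$ for all $\tau$, with $\nu\in\PP$ and $\eta>0$. Then $\int_0^\infty\I\dd\tau<\infty$. The square root of the second moment of $\rho(\tau)$ grows at rate at most $\I^{1/2}$, so it is $O(1+\sqrt\tau)$. Now (\ref{tan}), with $\mu_0=\rho(\tau)$ and $\mu_1=\nu$, gives $\eta\le C\,\I^{1/2}(1+\sqrt\tau)$. This contradicts the integrability of $\I$.

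For (c), note that the center of mass is conserved, and place it at the origin. On centered measures $\E$ controls the $q$th moment, so a centered minimizer $\mu_*$ exists. It is enough to prove (\ref{coerc}) when $\mu_0$ and $\mu_1$ are centered and $\E[\mu_0]\le\E[\rho(0)]$. The proofs of Theorem~\ref{lsi} and of (b) then apply unchanged.

The kernel $g+A$ is bounded below and tends to $+\infty$ at the origin. Hence there is $\delta>0$, depending only on $d$, $q$ and $\E[\rho(0)]$, such that $\mu_0$ gives mass at most $1/4$ to every ball of radius $\delta$. So for any $x_0$ and $x_0'$, a third point $x_0''$ lies at distance at least $\delta$ from both with probability at least $1/2$. Averaging $|v-v'|^2\le2|v-v''|^2+2|v'-v''|^2$ over this event, and using $\int v\dd\pi=0$, we get
$$
2\int|v|^2\dd\pi=\iint|v-v'|^2\dd\pi\dd\pi'\le8\iint_{|x_0-x_0'|\ge\delta}|v-v'|^2\dd\pi\dd\pi'\ .
$$
For $q\ge2$ there is $c_q>0$ with $B_A(z,z')\ge c_q|z|^{q-2}|z'-z|^2$. Thus (\ref{coerc}) holds with $\kappa=c_q\delta^{q-2}/4$. \lanbox

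For the Riesz kernels, solutions need not be regular in our sense. The same rate holds for solutions obtained by minimizing movements, with no regularity assumption.

\begin{thm}\label{jko}
Assume (\ref{range}), and let $V-\frac\kappa2|x|^2$ be convex, with $\kappa>0$. Let $\E[\rho_0]<\infty$ and $\eta>0$. For $n\ge0$, let $\rho_{n+1}$ minimize $\E+\frac1{2\eta}d_2(\cdot,\rho_n)^2$. Then
$$
\E[\rho_n]-\E[\mu_*]\le(1+2\kappa\eta)^{-n}\big(\E[\rho_0]-\E[\mu_*]\big)\ .
$$
Consequently, every limit curve of this scheme as $\eta\to0$ satisfies (\ref{rate}).
\end{thm}

\noindent{\bf Proof:} For $0<\sigma\le\eta$, let $\nu_\sigma$ minimize $\E+\frac1{2\sigma}d_2(\cdot,\rho_n)^2$, with $\nu_\eta=\rho_{n+1}$. Put $b_\sigma=d_2(\nu_\sigma,\rho_n)$. Apply Lemma~\ref{tangent} with $\mu_0=\nu_\sigma$ and $\mu_1=\mu_*$, and let $D^2=\int|v|^2\dd\pi$. Since $d_2(\mu_t,\rho_n)\le b_\sigma+tD$, minimality shows that the left side of (\ref{upper}) is at least $-b_\sigma D/\sigma$. By (\ref{coerc}),
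$$
\E[\nu_\sigma]-\E[\mu_*]\le\frac{b_\sigma D}\sigma-\frac\kappa2D^2\le\frac{b_\sigma^2}{2\kappa\sigma^2}\ .
$$
By \cite[Lemma 3.1.2 and Theorem 3.1.4]{AGS}, we have $\E[\nu_\sigma]\ge\E[\rho_{n+1}]$ and
$$
\E[\rho_n]-\E[\rho_{n+1}]=\frac{b_\eta^2}{2\eta}+\int_0^\eta\frac{b_\sigma^2}{2\sigma^2}\dd\sigma\ .
$$
The right side is therefore at least $2\kappa\eta(\E[\rho_{n+1}]-\E[\mu_*])$, which proves the discrete bound. The last statement follows by lower semicontinuity and (\ref{LSI}). \lanbox

We close with the range of exponents. The inequality (\ref{conv}) fails just below the Coulomb exponent. To see this, let $d\ge3$, $d-3<\lambda<d-2$, $V=|x|^2/2$ and $A=0$. Let $\mu$ minimize $\E$ among measures carried by a hyperplane through the origin. It has compact support and a bounded density on that hyperplane \cite{CHSV}. Since $\lambda+1<d-1$, the potential $U_\mu$ is $C^1$ on $\R^d$, and by symmetry $\mu$ is a steady state. If (\ref{conv}) held, the proof of Theorem~\ref{landscape} would make $\mu$ the unique minimizer. It would then be rotation invariant, which it is not.

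The range $d-2<\lambda<d-1$ is not covered by our argument, because there $a<0$ and (\ref{sign}) has the wrong sign. We do not know whether Theorem~\ref{main} holds in that range.

\end{document}
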